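\documentclass[a4paper,english,fontsize=11pt,parskip=half,abstracton]{scrartcl}
\usepackage{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,left=22mm,right=22mm,top=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[bookmarks=false]{hyperref}

\newtheorem*{ThmA}{Theorem~A}
\newtheorem*{ThmB}{Theorem~B}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Cor}[Lem]{Corollary}
\allowdisplaybreaks[1]

\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathrm{C}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\pc}{\mathrm{O}}
\newcommand{\tp}{\mathrm{t}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CE}{\mathcal{E}}
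\newcommand{\CW}{\mathcal{W}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ob}{\overline{b}}
\newcommand{\od}{\overline{d}}
\newcommand{\oH}{\overline{H}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\AGL}{\operatorname{AGL}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Bounding the number of characters in a block\\ modulo normal $p$-subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing
\maketitle
\begin{abstract}\noindent
Let $(u,b)$ be a subsection of a $p$-block $B$ of a finite group $G$. Sambale bounded $k_0(B)$, and $k(B)$ if the subsection is major, by a weighted sum of the Cartan invariants of the block of $\C_G(u)/\langle u\rangle$ dominated by $b$. We show that for $k_0(B)$ one may factor out an arbitrary normal $p$-subgroup $Q$ of $\C_G(u)$ containing $u$ and work with any single dominated block, at the cost of the factor $|Q:\langle u\rangle|$. For dominated blocks of maximal defect the same holds for $k(B)$, provided that $[Q,\C_G(u)]\le\pc_p(G)$ or $B$ has abelian defect groups. We also take character heights into account. The main tool is a square root of Knörr's generalized character, which is built from Gauss sums.
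\end{abstract}

\textbf{Keywords:} number of characters in a block, Cartan matrix, dominated blocks, Gauss sums\\
\textbf{AMS classification:} 20C15, 20C20

\section{Introduction}

Let $B$ be a $p$-block of a finite group $G$ with defect group $D$. We write $k(B)$, $k_h(B)$ and $l(B)$ for the numbers of irreducible characters, of irreducible characters of height $h$ and of irreducible Brauer characters in $B$. Many estimates for $k(B)$ start from a $B$-subsection $(u,b)$, that is, an element $u\in D$ and a block $b$ of $\C_G(u)$ with $b^G=B$. The subsection is called \emph{major} if $b$ has defect group $D$ too, so that $u\in\Z(D)$. Throughout we put
\[\CN:=\N_G(\langle u\rangle,b)/\C_G(u).\]
Let $C$ be the Cartan matrix of the block of $\C_G(u)/\langle u\rangle$ dominated by $b$, and let $W$ be a real matrix with $xWx^\tp\ge1$ for all non-zero integral rows $x$. Sambale~\cite[Theorems~A and B]{SambaleBound} proved
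\begin{align}
k(B)&\le\Bigl(|\CN|+\frac{|\langle u\rangle|-1}{|\CN|}\Bigr)\tr(WC)&&\text{if $(u,b)$ is major},\label{SA}\\
k_0(B)&\le k_0\bigl(\langle u\rangle\rtimes\CN\bigr)\tr(WC)&&\text{in general}.\label{SB}
\end{align}
In both cases the factor in front of $\tr(WC)$ is at most $|\langle u\rangle|$. These inequalities grew out of work of Brauer~\cite{BrauerBlSec2}, Külshammer--Wada~\cite{KW}, Héthelyi--Külshammer--Sambale~\cite{HKS} and Sambale~\cite{Sambalerefine}. As far as we know, they are still the strongest general bounds of their kind. Ardito and Sambale~\cite{AS} have used \eqref{SA} in their work on Brauer's Conjecture $k(B)\le|D|$.

To apply \eqref{SA} or \eqref{SB} one has to know $C$ and to find a good matrix $W$. This is difficult when $\C_G(u)$ has a large normal $p$-subgroup. For example, let $G=V\rtimes X$ where $V$ is a faithful $\FF_pX$-module of a $p'$-group $X$. The $k(GV)$-Theorem~\cite{GMRS} asserts that $k(G)\le|V|$, but we are not aware of a choice of $u$ and $W$ for which \eqref{SA} yields this in general. Another limitation concerns heights. If $l(b)=1$, then $k(B)$ can be replaced by $\sum_hp^{2h}k_h(B)$ in \eqref{SA} (see \cite{HKS}). As observed in \cite{SambaleBound}, this fails for the principal $2$-block of $\SL(2,3)$.

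In this paper we replace $\langle u\rangle$ by a larger normal $p$-subgroup $Q$ of $\C_G(u)$, which need not be central or even abelian. Then $b$ usually dominates many blocks of $\C_G(u)/Q$, and it turns out that one of them is enough.

We need a definition in order to include heights. Let $C$ be the Cartan matrix of a block with defect $d$ and $l$ irreducible Brauer characters. The \emph{height} of $x\in\ZZ^l\setminus\{0\}$ is the largest integer $h\ge0$ such that $p^{d-h}xC^{-1}$ is integral. For a positive semidefinite (symmetric) matrix $W\in\RR^{l\times l}$ let
\[w_h(W):=\inf\bigl\{xWx^\tp : x\in\ZZ^l\setminus\{0\}\text{ has height }h\bigr\}.\]

\begin{ThmA}
Let $(u,b)$ be a major subsection of a block $B$ of $G$ with defect group $D$. Let $Q$ be a normal $p$-subgroup of $\C_G(u)$ containing $u$, and suppose that $[Q,\C_G(u)]\le\pc_p(G)$ or that $D$ is abelian. Let $C$ be the Cartan matrix of any block $\ob$ of $\C_G(u)/Q$ which is dominated by $b$ and has defect group $D/Q$. If $W$ is a real matrix with $xWx^\tp\ge1$ for all $x\in\ZZ^{l(\ob)}\setminus\{0\}$, then
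\[\boxed{k(B)\le\Bigl(|\CN|+\frac{|\langle u\rangle|-1}{|\CN|}\Bigr)|Q:\langle u\rangle|\tr(WC)\le|Q|\tr(WC).}\]
If $[Q,\C_G(u)]$ lies in an abelian normal $p$-subgroup of $G$, then the same bound holds for every positive semidefinite $W$ with $\sum_{h\ge0}w_h(W)k_h(B)$ in place of $k(B)$.
\end{ThmA}

A block $\ob$ with the required properties always exists (see \cite[Theorem~9.9]{Navarro}). The choice $Q=\langle u\rangle$ is always allowed and gives \eqref{SA}. If in addition $l(b)=1$ and $W=(1)$, then $w_h(W)=p^{2h}$ and we recover the bound from \cite{HKS}. The choice $Q=\pc_p(G)\langle u\rangle$ is always allowed as well. For $u=1$ there is no condition on $Q$ at all, and the $k(GV)$-Theorem is the case $Q=V$, $C=W=(1)$.

For characters of height $0$ we need no hypothesis on $Q$ or on $\ob$.

\begin{ThmB}
Let $(u,b)$ be any subsection of a block $B$ of $G$, and let $Q$ be any normal $p$-subgroup of $\C_G(u)$ containing $u$. Let $C$ be the Cartan matrix of any block $\ob$ of $\C_G(u)/Q$ dominated by $b$. If $W$ is positive semidefinite with $xWx^\tp\ge1$ for all $x\in\ZZ^{l(\ob)}$ of height $0$, then
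\[\boxed{k_0(B)\le k_0\bigl(\langle u\rangle\rtimes\CN\bigr)|Q:\langle u\rangle|\tr(WC)\le|Q|\tr(WC).}\]
\end{ThmB}

In particular, $k_0(B)\le|Q|$ as soon as $b$ dominates a block of defect $0$ of $\C_G(u)/Q$, however large $D$ may be. Equality holds for all affine groups $\AGL(r,p)$. In Section~3 we also describe groups for which Theorem~B gives the exact value $k_0(B)=32^r$, while the right hand side of \eqref{SB} is at least $40^r$ for every subsection and every $W$.

We do not know whether the hypothesis on $Q$ in Theorem~A can be dropped. By Theorem~B, this question only arises from characters of positive height. The case of abelian $D$ in Theorem~A depends on the classification of finite simple groups through the theorem of Kessar--Malle~\cite{KM} that $k(B)=k_0(B)$ for such blocks. The remaining parts of Theorems~A and~B use neither the classification nor the $k(GV)$-Theorem.

\section{Proofs}

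The idea is easiest to see for a coprime semidirect product $G=V\rtimes X$ as above. Let $\eps:=e^{2\pi i/p}$. We construct a $\ZZ[\eps]$-linear combination $\psi$ of characters of $X$ such that $|\psi(s)|^2=|V:\C_V(s)|$, $\psi(1)=1$ and $\psi(s)\equiv0\pmod{1-\eps}$ for $s\ne1$. For $\chi\in\Irr(G)$ the number $y_\chi:=[\psi\chi_X,1_X]\in\ZZ[\eps]$ is non-zero, because $|X|y_\chi\equiv\chi(1)\not\equiv0$. On the other hand,
\[\sum_{\chi\in\Irr(G)}|y_\chi|^2=\frac1{|X|}\sum_{s\in X}|\C_V(s)||\psi(s)|^2=|V|.\]
Averaging over $\Gal(\QQ(\eps)|\QQ)$ gives $k(G)\le|V|$. In general, $\psi$ is a combination of Brauer characters of $\C_G(u)$. We multiply by $\psi$ and project onto $\ob$ in order to pull $W$ back to $b$. The resulting matrix is only semidefinite, so \eqref{SA} and \eqref{SB} do not apply to it, and we give a new argument for the factor involving $\CN$. For Theorem~A we also have to modify the characters of $G$ by means of Clifford theory.

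The generalized character $s\mapsto|V:\C_V(s)|$ and the use of congruences as above are due to Knörr~\cite{Knoerr}. Gow~\cite{Gow} and Robinson--Thompson~\cite{RT} exploited square roots of this function for self-dual modules.

Let $\CO$ be the localization of the ring of all algebraic integers at the maximal ideal which is used to define Brauer characters. Let $\fp$ be the maximal ideal of $\CO$, and let $\nu$ be the corresponding valuation with $\nu(p)=1$. For a finite group $H$ let $H^0$ be the set of $p$-regular elements and
\[[x,y]_H^0:=\frac1{|H|}\sum_{s\in H^0}x(s)\overline{y(s)}.\]
Class functions on $H^0$ are extended to $H$ by zero when necessary. The component of a class function $x$ in a block $b$ is denoted by $x_b$. We identify the elements of $\CC\IBr(b)$ with their rows of coefficients. Let $\Phi_\phi$ be the projective indecomposable character of $\phi\in\IBr(H)$. We use the following standard facts (see \cite[Chapters~2--4 and 9]{Navarro}).

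\begin{enumerate}[(F1)]
\item The coefficient of $\phi$ in $x\in\CC\IBr(H)$ is $[x,\Phi_\phi]_H^0$, and $\Phi_\phi(s)/|\C_H(s)|\in\CO$ for $s\in H^0$. Hence, all values of $x$ lie in $\CO$ (respectively $\fp$) if and only if all coefficients do.

\item Let $b$ be a block of $H$ with defect $d$ and Cartan matrix $C_b$, and let $a:=\nu(|H|)$. Then $C_b^{-1}=([\phi,\mu]_H^0)_{\phi,\mu\in\IBr(b)}$, and distinct blocks are orthogonal. The matrix $\widetilde C_b:=p^dC_b^{-1}$ is integral and has rank $1$ modulo $p$. The minimum of $\nu(\phi(1))$ for $\phi\in\IBr(b)$ is $a-d$. By Brauer~\cite{BrauerNotes}, $\dim b:=\sum_{\xi\in\Irr(b)}\xi(1)^2$ has valuation $2a-d$.

\item Let $Q$ be a normal $p$-subgroup of $H$ and $\delta_Q(s):=|Q:\C_Q(s)|$ for $s\in H^0$. The natural map identifies the $p$-regular classes and the Brauer characters of $H$ with those of $H/Q$. Moreover, $\C_{H/Q}(sQ)=\C_H(s)Q/Q$ for $s\in H^0$, and therefore
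\[[x,y]^0_{H/Q}=|Q|\,[x/\delta_Q,y]_H^0.\]

\item For $Q$ as in (F3), the block idempotent $e_b$ is supported on $\C_H(Q)^0$. Since $x_b(g)=x(ge_b)$, multiplication by a class function of $H/\C_H(Q)$ commutes with the projection $x\mapsto x_b$.
\end{enumerate}

We write $\iota_Q$ for the indicator function of $\C_H(Q)^0$ on $H^0$. The height of a non-zero $y\in\ZZ[\eps]\IBr(b)$ is the largest $h$ such that all entries of $y\widetilde C_b$ lie in $p^h\ZZ[\eps]$. This extends the definition in the introduction.

\begin{Lem}\label{hzero}
With the notation of \textup{(F2)}, an element $x\in\CO\IBr(b)$ satisfies $x\widetilde C_b\not\equiv0\pmod\fp$ if and only if $\nu(x(1))=a-d$. If both $x$ and $y$ have this property, then $x\widetilde C_by^\tp\notin\fp$.
\end{Lem}
\begin{proof}
We have $x(1)=\sum_{\phi\in\IBr(b)}\Phi_\phi(1)[x,\phi]_H^0$, and $p^a$ divides every $\Phi_\phi(1)$. So over $\CO/\fp$ the kernel of $\widetilde C_b$ lies in the kernel of the non-zero linear form $x\mapsto x(1)/p^{a-d}$. Both kernels are hyperplanes, and the first claim follows. The second claim holds, because a symmetric matrix of rank $1$ is a scalar multiple of $v^\tp v$ for some row $v$.
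\end{proof}

Next we construct $\psi$. The products of Gauss sums below occur in Kondo's work~\cite{Kondo} on general linear groups. The integrality statement is closely related to the isomorphism between Brauer character rings and endomorphism rings of Gelfand--Graev representations (see Li--Shotton~\cite{LS}). We give a direct proof, modelled on the usual proof of the Hasse--Davenport relation.

\begin{Prop}\label{gauss}
Let $X$ be any finite group and $V$ a finite $\FF_pX$-module. Then there exists $\psi\in\ZZ[\eps]\IBr(X)$ such that for all $s\in X^0$ the following holds:
\begin{enumerate}[(i)]
\item $|\psi(s)|^2=|V:\C_V(s)|$,
\item $\psi(s)=1$ if $s$ acts trivially on $V$, and $\psi(s)\in\fp$ otherwise.
\end{enumerate}
\end{Prop}
\begin{proof}
We may assume that $r:=\dim V\ge1$.

\textbf{Step~1:} Definition of $\psi$.\\
Choose a generator of $\FF_{p^{r!}}^\times$, and for $1\le e\le r$ let $\gamma_e$ be its norm in $\FF_{p^e}$. Then $\gamma_e$ generates $\FF_{p^e}^\times$, and $\gamma_e$ is the norm of $\gamma_{ek}$ whenever $ek\le r$. Let $\Tr_e$ be the trace from $\FF_{p^e}$ to $\FF_p$. For $\alpha\in\CC^\times$ with $\alpha^{p^e}=\alpha$ we define
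\[g_e(\alpha):=-\sum_{j=0}^{p^e-2}\eps^{\Tr_e(\gamma_e^j)}\alpha^j.\]
This is the negative of a Gauss sum. Thus $g_e(1)=1$, $g_e(\alpha^p)=g_e(\alpha)$ and $|g_e(\alpha)|^2=p^e$ for $\alpha\ne1$. Since $\eps\equiv1\pmod\fp$, we also have $g_e(\alpha)\in\fp$ for $\alpha\ne1$. The Hasse--Davenport relation (see \cite[Chapter~11]{IR}) states that
\begin{equation}\label{HD}
g_{ek}(\alpha)=g_e(\alpha)^k\qquad(ek\le r).
\end{equation}
For $s\in X^0$ let $f_s=\prod_\alpha(z-\alpha)^{m_\alpha}\in\CC[z]$ be the polynomial whose roots are the lifted eigenvalues of $s$ on $V$. As $V$ is defined over $\FF_p$, we have $m_{\alpha^p}=m_\alpha$. For an orbit $\omega$ of the map $\alpha\mapsto\alpha^p$ on the roots of $f_s$ we write $m_\omega:=m_\alpha$ and $g_\omega:=g_{|\omega|}(\alpha)$ where $\alpha\in\omega$. Then
\[\psi(s):=\prod_\omega g_\omega^{m_\omega}\]
is a class function on $X^0$ which satisfies (i) and (ii). It remains to show that $\psi$ lies in the ring $\Lambda:=\ZZ[\eps]\IBr(X)$. The coefficients of $f_s$, as functions of $s$, do lie in $\Lambda$, since up to signs they are the Brauer characters of the exterior powers of $V$.

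\textbf{Step~2:} A trace formula.\\
Since $f_s(z)$ divides $f_s(z^p)$, the algebra $\CC[z]/(f_s)$ has an endomorphism $F$ with $F(z)=z^p$. For $j\ge0$ and $e\ge1$ consider the linear map $z^jF^e\colon v(z)\mapsto z^jv(z^{p^e})$. Its matrix entries with respect to $1,z,\ldots,z^{r-1}$ are obtained by division with remainder. So they are integral polynomials in the coefficients of $f_s$, and these polynomials do not depend on $s$.

The algebra is the direct sum of the ideals $A_\alpha\cong\CC[z]/(z-\alpha)^{m_\alpha}$, and $z^jF^e$ maps $A_{\alpha^{p^e}}$ to $A_\alpha$. If $\alpha^{p^e}=\alpha$, then $z^{p^e}-\alpha\equiv p^e(z-\alpha)\pmod{(z-\alpha)^2}$. In this case $z^jF^e$ is triangular on $A_\alpha$ with respect to the basis $(z-\alpha)^i$, with diagonal entries $\alpha^jp^{ei}$. Hence,
\begin{equation}\label{trform}
\tr(z^jF^e)=\sum_{\alpha^{p^e}=\alpha}\alpha^j\sum_{i=0}^{m_\alpha-1}p^{ei}.
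\end{equation}
This number depends only on $j$ modulo $p^e-1$, and it does not change if $j$ is replaced by $pj$. Taking $j=0$ we obtain the identity of power series
\[\det(1-TF)=\exp\Bigl(-\sum_{e\ge1}\tr(F^e)\frac{T^e}e\Bigr)=\prod_\omega\prod_{i=0}^{m_\omega-1}\bigl(1-p^{i|\omega|}T^{|\omega|}\bigr).\]
Let $\Delta(s)$ be the coefficient of $T^r$ in this polynomial of degree $r$. Then $\Delta\in\Lambda$, and every value of $\Delta$ is a power of $p$ up to sign.

\textbf{Step~3:} An Euler product.\\
Let $Y$ be a set of representatives for the Galois orbits of the non-zero elements of degree at most $r$ over $\FF_p$. If $y\in Y$ has degree $e$, we write $y=\gamma_e^j$ and put $F_y:=\eps^{\Tr_e(y)}z^jF^e$. By Step~2, the coefficients of the power series
\[L_s(T):=\prod_{y\in Y}\det\bigl(1-T^{\deg y}F_y\bigr)^{-1}\]
lie in $\Lambda$ as functions of $s$. For $ek\le r$ we have $F_y^k=\eps^{\Tr_{ek}(y)}z^{j'}F^{ek}$ where $j':=j(p^{ek}-1)/(p^e-1)$, and $y=\gamma_{ek}^{j'}$. Since $y$ has $e$ conjugates, \eqref{trform} and \eqref{HD} give the following congruences modulo $T^{r+1}$:
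\begin{align*}
\log L_s(T)&\equiv\sum_{e=1}^r\frac{T^e}e\sum_{j=0}^{p^e-2}\eps^{\Tr_e(\gamma_e^j)}\tr(z^jF^e)
=-\sum_{e=1}^r\frac{T^e}e\sum_{\alpha^{p^e}=\alpha}g_e(\alpha)\sum_{i=0}^{m_\alpha-1}p^{ei}\\
&\equiv-\sum_\omega\sum_{i=0}^{m_\omega-1}\sum_{k\ge1}\frac1k\bigl(g_\omega p^{i|\omega|}T^{|\omega|}\bigr)^k.
\end{align*}
It follows that
\[L_s(T)\equiv\prod_\omega\prod_{i=0}^{m_\omega-1}\bigl(1-g_\omega p^{i|\omega|}T^{|\omega|}\bigr)\pmod{T^{r+1}}.\]
The coefficient of $T^r$ on the right is $\psi(s)\Delta(s)$. Therefore $\psi\Delta\in\Lambda$.

We have $\prod_c(\Delta-c)=0$ where $c$ runs through the values of $\Delta$. Expanding this product shows that $p^k\in\Delta\Lambda$ for some $k\ge0$. Thus $p^k\psi\in\Lambda$. By (F1), the coefficients of $\psi$ also lie in $\CO$. As $\ZZ[\eps]$ has only one prime ideal above $p$, we have $\ZZ[\eps,1/p]\cap\CO=\ZZ[\eps]$. Hence, $\psi\in\Lambda$.
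\end{proof}

For instance, if $X=Q_8\le\SL(2,3)$ and $V=\FF_3^2$, then $\psi$ takes the values $1$, $-3$, $3$ on the elements of order $1$, $2$, $4$. Its coefficients with respect to $\Irr(X)$ are $2,-1,-1,-1,1$.

In the next three results $H$ is an arbitrary finite group, $Q$ is a normal $p$-subgroup and $\oH:=H/Q$. Let $b$ be a block of $H$ with defect $d$. Let $\ob$ be a block of $\oH$ dominated by $b$, with defect $\od$ and Cartan matrix $C$. We apply Proposition~\ref{gauss} to $H/\C_H(Q)$ and the direct sum $V$ of the factors of an $H$-chief series of $Q$. By coprime action, $|V:\C_V(s)|=\delta_Q(s)$ for $s\in H^0$. After inflation we obtain $\psi\in\ZZ[\eps]\IBr(H)$ with
\begin{equation}\label{psi}
|\psi|^2=\delta_Q,\qquad\psi\equiv\iota_Q\pmod\fp.
\end{equation}

\begin{Lem}\label{pull}
For every positive semidefinite $W\in\RR^{l(\ob)\times l(\ob)}$ there exists a positive semidefinite $\CW\in\RR^{l(b)\times l(b)}$ with the following properties:
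\begin{enumerate}[(i)]
\item $\tr(\CW C_b)\le|Q|\tr(WC)$.
\item If $x\in\ZZ\IBr(H)$ and $(\psi x)_{\ob}$ is non-zero of height $h$, then $x_b\CW x_b^\tp\ge w_h(W)$.
\end{enumerate}
\end{Lem}
\begin{proof}
By (F4), $(\psi x)_{\ob}=(\psi x_b)_{\ob}=x_bS$ for a matrix $S$ over $\ZZ[\eps]$. Let
\[\CW:=\frac1{p-1}\sum_{\sigma\in\Gal(\QQ(\eps)|\QQ)}\sigma(S)W\overline{\sigma(S)}^\tp.\]
This matrix is real and positive semidefinite.

(i) Since $W$ is a sum of matrices $v^\tp v$ with real rows $v$, we may assume that $W=v^\tp v$. Let $\Phi:=\sum_\phi v_\phi\Phi_\phi$, formed with the projective indecomposable characters of $\ob$. The row $d_\xi$ of decomposition numbers of $\xi\in\Irr(b)$ satisfies
\[d_\xi Sv^\tp=[\psi\xi,\Phi]^0_{\oH}=|Q|\,[\xi,\overline\psi\Phi/\delta_Q]_H^0\]
by (F1) and (F3). Bessel's inequality and \eqref{psi} yield
\[\sum_{\xi\in\Irr(b)}|d_\xi Sv^\tp|^2\le|Q|^2[\Phi/\delta_Q,\Phi]_H^0=|Q|\,[\Phi,\Phi]^0_{\oH}=|Q|\tr(WC).\]
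Extend $\sigma$ such that it fixes all roots of unity of $p'$-order. Then $\sigma(S)$ belongs to $\sigma(\psi)$ and $|\sigma(\psi)|^2=\delta_Q$. So the same estimate holds for $\sigma(S)$. The claim follows from $\tr(\CW C_b)=\sum_\xi d_\xi\CW d_\xi^\tp$.

(ii) Write $x_bS=\sum_{i=0}^{p-1}y_i\eps^i$ with integral rows $y_i$. Then
\[(p-1)x_b\CW x_b^\tp=(p-1)\sum_iy_iWy_i^\tp-\sum_{i\ne j}y_iWy_j^\tp=\sum_{i<j}(y_i-y_j)W(y_i-y_j)^\tp.\]
Any $p-1$ of the powers of $\eps$ form a $\ZZ$-basis of $\ZZ[\eps]$, and the sum of all $p$ powers is $0$. Hence, the rows $y_i\widetilde C_{\ob}$ are all congruent modulo $p^h$, but not all congruent modulo $p^{h+1}$. Consequently, at least $p-1$ of the differences $y_i-y_j$ with $i<j$ have height exactly $h$.
\end{proof}

The following lemma is the reason why a single dominated block suffices.

\begin{Lem}\label{cover}
There exists $c\in\QQ$ with $\nu(c)=d-\od-\nu(|Q|)$ such that $(\iota_Qx)_{\ob}$ and $cx$ agree on $\C_H(Q)^0$ for every $x\in\CC\IBr(b)$.
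\end{Lem}
\begin{proof}
Let $M:=\C_H(Q)Q/Q\unlhd\oH$. On $\oH^0$ the function $\iota_Q$ is the indicator function of $M^0$. For $\tau\in\Irr(M)\cup\IBr(M)$, the restriction $((\tau^{\oH})_{\ob})_M$ is $\oH$-invariant and involves only conjugates of $\tau$. Thus,
\[((\tau^{\oH})_{\ob})_M=c_\tau(\tau^{\oH})_M\]
for some $c_\tau\in\QQ$ which depends only on the orbit of $\tau$. If $\tau\in\Irr(M)$ has decomposition numbers $d_{\tau\mu}$, then restriction to $M^0$ gives
\[\sum_{\mu\in\IBr(M)}d_{\tau\mu}(c_\tau-c_\mu)(\mu^{\oH})_M=0.\]
The functions $(\mu^{\oH})_M$ for distinct orbits are linearly independent and $d_{\tau\mu}\ge0$. Hence, $c_\tau=c_\mu$ whenever $d_{\tau\mu}\ne0$. So $c_\tau$ is constant on every $\oH$-orbit of blocks of $M$.

Now $b$ covers a single orbit of blocks of $\C_H(Q)$. Each of these dominates just one block of $\C_H(Q)/\Z(Q)\cong M$, since $\Z(Q)$ is a central $p$-subgroup (see \cite[Theorem~9.10]{Navarro}). Therefore, $c_\mu$ has the same value $c$ for all constituents $\mu$ of all $\phi_M$ with $\phi\in\IBr(b)$. As $\iota_Qx=(x_M)^{\oH}/|\oH:M|$, it follows that $(\iota_Qx)_{\ob}$ and $cx$ agree on $M^0$.

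To compute $c$, let $\rho:=\sum\xi(1)\xi$ where $\xi$ runs through $\Irr(b)\cap\Irr(\oH)$. The image of $e_b$ in $\CC\oH$ is $|\oH|^{-1}\sum_{g\in\oH}\rho(g^{-1})g$. Since $e_b$ is supported on $\C_H(Q)^0$, the character $\rho$ vanishes outside $M^0$ and $\rho(1)/|\oH|=\dim b/|H|$. Taking $x=\rho$ and evaluating at $1$, we get $\dim\ob=c\dim b/|Q|$. The value of $\nu(c)$ follows from (F2).
\end{proof}

Let $\kappa(b)$ be the infimum of $\tr(\CW C_b)$ over all positive semidefinite $\CW$ with $w_0(\CW)\ge1$.

\begin{Prop}\label{kappa}
We have $\kappa(b)\le|Q|\kappa(\ob)$.
\end{Prop}
\begin{proof}
Let $x\in\ZZ\IBr(b)$ be of height $0$, and let $t:=\nu(|\oH|)-\od$. By Lemmas~\ref{hzero} and \ref{cover}, $(\iota_Qx)_{\ob}(1)=cx(1)$ has valuation $t$. By \eqref{psi} and (F1), the coefficients of $\psi x-\iota_Qx$ lie in $\fp$. Since all Brauer character degrees in $\ob$ are divisible by $p^t$, also $(\psi x)_{\ob}(1)$ has valuation $t$. So $(\psi x)_{\ob}$ has height $0$ by Lemma~\ref{hzero}. This shows that $w_0(\CW)\ge w_0(W)$ in Lemma~\ref{pull}, and the claim follows.
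\end{proof}

Now let $(u,b)$ be a $B$-subsection. We set $H:=\C_G(u)$, $U:=\langle u\rangle$, $q:=|U|$ and $n:=|\CN|$. For $\chi\in\Irr(B)$ the row $d_\chi^u$ of generalized decomposition numbers is the $b$-component of the function $s\mapsto\chi(us)$ on $H^0$.

\begin{Lem}[{Broué~\cite{Broue}, see \cite[Proposition~1.36]{habil}}]\label{broue}
If $\chi\in\Irr(B)$ has height $0$, then $d^u_\chi\widetilde C_b\overline{d^u_\chi}^\tp\notin\fp$. In particular, $d^u_\chi\widetilde C_b\not\equiv0\pmod\fp$.
\end{Lem}

For a class function $\alpha$ on $G$ and $\tau\in\ZZ\Irr(U)$ we define a class function on $H^0$ by
\[\alpha_\tau(s):=\frac1q\sum_{v\in U}\alpha(vs)\overline{\tau(v)},\]
and we abbreviate $\alpha_{\tau,b}:=(\alpha_\tau)_b$. Then $\alpha(us)=\sum_{\lambda\in\Irr(U)}\lambda(u)\alpha_\lambda(s)$ and $(\alpha_\tau)^\gamma=\alpha_{\tau^\gamma}$ for $\gamma\in\CN$. If $\chi$ is a character and $\lambda\in\Irr(U)$, then $\chi_\lambda\in\ZZ\IBr(H)$, as it is afforded by an eigenspace of $u$. We call a finite family $\mathcal A$ of class functions on $G$ a \emph{Bessel family} if $\sum_{\alpha\in\mathcal A}|[\alpha,\beta]|^2\le[\beta,\beta]$ for every class function $\beta$. Every subset of $\Irr(G)$ is an example.

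Let $I\le\Irr(U)$ be the group of characters fixed by the Sylow $p$-subgroup of the abelian group $\CN$. Above $\lambda\in\Irr(U)$ there are $|\CN_\lambda|$ irreducible characters of $U\rtimes\CN$, each of degree $|\CN:\CN_\lambda|$. Hence,
\begin{equation}\label{k0}
k_0(U\rtimes\CN)=\sum_{\lambda\in I/\CN}|\CN_\lambda|.
\end{equation}
If $p\nmid n$, then $I=\Irr(U)$ and this number is $n+\frac{q-1}n$. The next lemma takes the place of the matrix calculations in \cite{SambaleBound}. The cycles in its proof play the role of the quadratic forms of type $A$ used there.

\begin{Lem}\label{list}
There exists a finite list $\CE$ of elements of $\ZZ\Irr(U)$ with the following properties:
\begin{enumerate}[(i)]
\item Let $f\colon\ZZ\Irr(U)\to\CC$ be additive and $\CN$-invariant. If $\sum_{\lambda\in I}\lambda(u)f(\lambda)\notin\fp$, then $f(\tau)\notin\fp$ for at least two members $\tau$ of $\CE$.
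\item Let $f\colon\ZZ\Irr(U)\to\QQ(\zeta)$ be additive, where $\zeta$ is a root of unity of $p'$-order. If $\sum_{\lambda\in\Irr(U)}\lambda(u)f(\lambda)$ is an algebraic integer, then so is $f(\tau)$ for every $\tau\in\CE$.
\item For every Bessel family $\mathcal A$ and every positive semidefinite $\CW\in\RR^{l(b)\times l(b)}$ we have
\[\sum_{\alpha\in\mathcal A}\sum_{\tau\in\CE}\alpha_{\tau,b}\CW\,\overline{\alpha_{\tau,b}}^\tp\le\frac2qk_0(U\rtimes\CN)\tr(\CW C_b).\]
\end{enumerate}
\end{Lem}
\begin{proof}
If $u=1$, let $\CE:=(1_U,1_U)$. Then (i) and (ii) are trivial. If $u\ne1$, let $J\le I$ be the subgroup of order $p$. Choose representatives for the $\CN$-orbits on the set of cosets $I/J$. In each chosen coset take a maximal set $\lambda_1,\ldots,\lambda_m$ of pairwise non-conjugate elements. Altogether these characters represent every $\CN$-orbit on $I$ exactly once. Whenever $m\ge2$, we put the cycle
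\[\lambda_1-\lambda_2,\quad\lambda_2-\lambda_3,\quad\ldots,\quad\lambda_m-\lambda_1\]
into $\CE$.

(i) Suppose that $f(\tau)\in\fp$ for all members of $\CE$ with at most one exception. Since every cycle has sum $0$, there is no exception. By $\CN$-invariance, $f$ is constant modulo $\fp$ on every coset of $J$ in $I$. The values $\lambda(u)$ on such a coset add up to $0$. Hence, $\sum_{\lambda\in I}\lambda(u)f(\lambda)\in\fp$.

(ii) Let $\tau=\lambda-\mu$. Remove one element from each coset of $J$ in $\Irr(U)$, including $\mu$. The values at $u$ of the remaining characters form a $\ZZ$-basis of $\ZZ[e^{2\pi i/q}]$, and so a $\ZZ[\zeta]$-basis of the ring of integers of $\QQ(\zeta,e^{2\pi i/q})$. With respect to this basis, the coefficient of $\lambda(u)$ in the given sum is $f(\tau)$.

(iii) If $\tau=\lambda-\mu\in\CE$ and $\gamma\in\CN$, then $[\tau^\gamma,\tau]=[\lambda^\gamma,\lambda]+[\mu^\gamma,\mu]$, because $\lambda$ and $\mu$ are not conjugate. Together with \eqref{k0} we obtain
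\begin{equation}\label{cost}
[\tau^\gamma,\tau]\ge0,\qquad\sum_{\tau\in\CE}\sum_{\gamma\in\CN}[\tau^\gamma,\tau]\le2k_0(U\rtimes\CN).
\end{equation}
Moreover, every $\tau\in\CE$ vanishes outside the generators of $U$. Both statements hold for $u=1$ as well.

We may assume that $\CW=y^\tp y$ for a real row $y$. Let $\Phi:=\sum_{\phi\in\IBr(b)}y_\phi\Phi_\phi$, so that $[\Phi,\Phi]=\tr(\CW C_b)$. For $\tau\in\CE$ define a class function $\beta$ on $H$ by $\beta(vs):=\tau(v)\Phi(s)/q$ for $v\in U$ and $s\in H^0$, and by $0$ elsewhere. Frobenius reciprocity gives
\[[\alpha,\beta^G]=[\alpha_\tau,\Phi]_H^0=\alpha_{\tau,b}y^\tp.\]
The $p$-part of every element in the support of $\beta$ generates $U$. So only elements of $\N_G(U)$ can conjugate one such element to another, and
\[[\beta^G,\beta^G]=\sum_{\gamma\in\N_G(U)/H}[\beta^\gamma,\beta]=\frac1q\sum_{\gamma\in\N_G(U)/H}[\tau^\gamma,\tau][\Phi^\gamma,\Phi].\]
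If $\gamma\notin\CN$, then $b^\gamma\ne b$ and $[\Phi^\gamma,\Phi]=0$. Otherwise $|[\Phi^\gamma,\Phi]|\le[\Phi,\Phi]$ by the Cauchy--Schwarz inequality. Now (iii) follows from the Bessel property and \eqref{cost}.
\end{proof}

\begin{Prop}\label{propB}
We have $k_0(B)\le k_0(U\rtimes\CN)\kappa(b)/q$, and Theorem~B holds.
\end{Prop}
\begin{proof}
Let $\chi\in\Irr(B)$ be of height $0$. Let $d$ be the defect of $b$ and $a:=\nu(|H|)$. The function $f(\tau):=\chi_{\tau,b}(1)/p^{a-d}$ is additive, $\CN$-invariant and integer-valued. The $\CN$-orbits on $\Irr(U)\setminus I$ have length divisible by $p$, and $\lambda(u)\equiv1\pmod\fp$ for all $\lambda$. By Lemmas~\ref{hzero} and \ref{broue},
\[\sum_{\lambda\in I}\lambda(u)f(\lambda)\equiv\sum_{\lambda\in\Irr(U)}\lambda(u)f(\lambda)=\frac{d_\chi^u(1)}{p^{a-d}}\not\equiv0\pmod\fp.\]
By Lemma~\ref{list}(i), $\chi_{\tau,b}$ has height $0$ for at least two members $\tau$ of $\CE$. If $w_0(\CW)\ge1$, then $\chi$ contributes at least $2$ to the left hand side of Lemma~\ref{list}(iii). This proves the first claim. In the situation of Theorem~B we have $\kappa(b)\le|Q|\tr(WC)$ by Proposition~\ref{kappa}. The inequality $k_0(U\rtimes\CN)\le q$ is part of \cite[Theorem~B]{SambaleBound}.
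\end{proof}

For a character of positive height, the $\ob$-component of $\psi\chi_\tau$ may vanish for all $\tau$. We avoid this by dividing out the contribution of a normal $p$-subgroup of $G$.

\begin{Lem}\label{strip}
Let $R$ be a normal $p$-subgroup of $G$ centralized by $u$. For every $\chi\in\Irr(G)$ there exists a class function $\chi'$ on $G$ such that the following holds, where $\theta\in\Irr(R)$ lies under $\chi$:
\begin{enumerate}[(i)]
\item $(\chi')_{\chi\in\Irr(G)}$ is a Bessel family.
\item $\chi'(g)=\chi(g)/\theta(1)$ if the $p'$-part of $g$ centralizes $R$.
\item $\chi'_\lambda\in\ZZ\IBr(H)$ for every $\lambda\in\Irr(U)$.
\item $|G:R\C_H(s)|\chi'(us)/\chi'(1)$ is an algebraic integer for every $s\in H^0$.
\end{enumerate}
\end{Lem}
\begin{proof}
We fix one character $\theta$ in each $G$-orbit on $\Irr(R)$. Let $L:=G_\theta$, and let $\xi\in\Irr(L|\theta)$ be the Clifford correspondent of $\chi$. Let $\Theta$ be a representation affording $\theta$, and let $\widehat L$ be the group of all $(g,A)\in L\times\GL(\theta(1),\CC)$ with
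\[\det(A)^{|R|}=1,\qquad A\Theta(x)A^{-1}=\Theta(gxg^{-1})\quad(x\in R).\]
This is a central extension of $L$ by a finite $p$-group. We identify $R$ with the normal subgroup $\{(x,\Theta(x)):x\in R\}$. Then $\widehat\theta(g,A):=\tr(A)$ extends $\theta$. By Gallagher's theorem, the inflation of $\xi$ equals $\widehat\theta\eta$ for some $\eta\in\Irr(\widehat L/R)$.

Every $s\in L^0$ has a unique $p$-regular preimage $\widehat s$. The determinantal order of $\widehat\theta$ is a power of $p$, so $\widehat\theta$ restricts to the canonical extension of $\theta$ to $R\langle\widehat s\rangle$. By a theorem of Glauberman (see \cite[Theorem~13.6]{Isaacs}), $\widehat\theta(\widehat s)$ is a non-zero rational integer. For $g\in L$ with $p'$-part $s$ let $\vartheta(g):=\widehat\theta(\widehat s)$. By (F3), elements in the same coset of $R$ have conjugate $p'$-parts. Hence, $\vartheta$ is a class function of $L/R$. We define
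\[\chi':=(\xi/\vartheta)^G.\]

(i) Let $\beta$ be a class function on $G$, and let $\beta_\theta$ be the orthogonal projection of $\beta_L$ onto $\CC\Irr(L|\theta)$. This space contains $\xi/\vartheta$. Since $\vartheta$ is real and $|\vartheta|\ge1$, we obtain
\[\sum_{\chi\in\Irr(G|\theta)}|[\chi',\beta]|^2=\sum_{\xi\in\Irr(L|\theta)}|[\xi,\beta_\theta/\vartheta]|^2\le[\beta_\theta,\beta_\theta]=\sum_{\chi\in\Irr(G|\theta)}|[\chi,\beta]|^2.\]
Now sum over the chosen characters $\theta$.

(ii) If $s$ is a $p$-regular element of the normal subgroup $\C_G(R)$, then $\widehat s=(s,1)$ and $\widehat\theta(\widehat s)=\theta(1)$.

For the remaining parts let $g\in L$ with $p$-part $v\in\C_G(R)$ and $p'$-part $s$. We set $\widehat g:=(v,1)\widehat s$. Then $\widehat\theta(\widehat g)=\vartheta(g)$ and
\begin{equation}\label{eta}
(\xi/\vartheta)(g)=\eta(\widehat g).
\end{equation}
The preimage of $\C_L(g)$ centralizes both $(v,1)$ and $\widehat s$, and so it centralizes $\widehat g$.

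(iii) The group $\{(v,1):v\in U\}$ is central in the preimage of $L\cap H$. By \eqref{eta}, the function $(\xi/\vartheta)_\lambda$ on $(L\cap H)^0$ is afforded by the $\lambda$-eigenspace of this group in a module with character $\eta$. So it lies in $\ZZ\IBr(L\cap H)$ by (F3). The same applies to every $G$-conjugate of $(L,\theta,\xi)$, since $U\le\C_G(R)$. As $U$ is central in $H$, the operation $\alpha\mapsto\alpha_\lambda$ commutes with induction from subgroups of $H$ containing $U$. The claim follows from Mackey's formula for $(\chi')_H$.

(iv) Let $g:=us$, so that $\C_G(g)=\C_H(s)$. Let $g_1,\ldots,g_m$ represent the classes of $L$ contained in the $G$-class of $g$. We have $\chi'(1)=|G:L|\eta(1)$ and $|\C_R(g_i)|=|\C_R(g)|$. The induction formula and \eqref{eta} give
\[\frac{|G:R\C_G(g)|\chi'(g)}{\chi'(1)}=\sum_{i=1}^m\frac{|L:R\C_L(g_i)|\eta(\widehat{g_i})}{\eta(1)}.\]
The class length of $\widehat{g_i}R$ in $\widehat L/R$ divides $|L:R\C_L(g_i)|$. Hence, every summand is an integral multiple of a value of the central character of $\eta$.
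\end{proof}

In this situation let $h_R(\chi)$ be the height of $\chi$ minus $\nu(\theta(1))$. We prove Theorem~A in the following more precise form.

\begin{Prop}\label{propA}
Let $(u,b)$ be major. Let $Q\unlhd H$ and $R\unlhd G$ be $p$-subgroups with $u\in Q$ and $[Q,H]\le R$. Let $\ob$ be a block of $H/Q$ dominated by $b$, with defect group $D/Q$ and Cartan matrix $C$. Then $h_R(\chi)\ge0$ for all $\chi\in\Irr(B)$, and for every positive semidefinite $W$ we have
\[\sum_{\chi\in\Irr(B)}w_{h_R(\chi)}(W)\le\Bigl(n+\frac{q-1}n\Bigr)|Q:U|\tr(WC).\]
\end{Prop}
\begin{proof}
Since $R\le D$ and $u\in\Z(D)$, Lemma~\ref{strip} applies. As $(u,b)$ is major, $\CN$ is induced by the inertial quotient of $B$ (see \cite[Section~1]{SambaleBound}). Hence, $p\nmid n$ and $I=\Irr(U)$. Choose $\phi\in\IBr(b)$ with $\nu(\phi(1))$ minimal. Then $\phi_0:=\sum_{\gamma\in\CN}\phi^\gamma$ is $\CN$-invariant and has height $0$ by Lemma~\ref{hzero}. Let $\CS$ be a set of representatives for the $p$-regular classes of $H$.

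Fix $\chi\in\Irr(B)$ and put $h:=h_R(\chi)$ and $t:=|G|/\chi'(1)$. Then $\nu(t)=d-h$ where $p^d=|D|$. The function
\[f(\tau):=t\,[\iota_R\chi'_\tau,\phi_0]_H^0\qquad(\tau\in\ZZ\Irr(U))\]
is additive and $\CN$-invariant.

\textbf{Step~1:} $f(\tau)\notin\fp$ for at least two members $\tau$ of $\CE$.\\
Let $\omega_\chi(g):=|G:\C_G(g)|\chi(g)/\chi(1)$ for $g\in G$. If $g\notin\C_G(R)$, then $\omega_\chi(g)\in\fp$ (see \cite[Lemma~4.7]{Navarro}). Let $\chi_0\in\Irr(B)$ be of height $0$. Using Lemma~\ref{strip}(ii) and $\omega_\chi\equiv\omega_{\chi_0}\pmod\fp$, we compute
\begin{align*}
\sum_{\lambda\in\Irr(U)}\lambda(u)f(\lambda)&=\sum_{s\in\CS}\iota_R(s)\omega_\chi(us)\overline{\phi_0(s)}\\
&\equiv\sum_{s\in\CS}\omega_{\chi_0}(us)\overline{\phi_0(s)}=\frac{|G|}{p^d\chi_0(1)}d^u_{\chi_0}\widetilde C_b\phi_0^\tp\pmod\fp.
\end{align*}
The last number is a unit of $\CO$ by Lemmas~\ref{hzero} and \ref{broue}. So Lemma~\ref{list}(i) applies.

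\textbf{Step~2:} If $\tau\in\CE$ and $f(\tau)\notin\fp$, then $y:=(\psi\chi'_\tau)_{\ob}$ is non-zero of height $h$.\\
Let $x:=\chi'_\tau$. Then $x\in\ZZ\IBr(H)$ by Lemma~\ref{strip}(iii). By Lemma~\ref{strip}(iv) and Lemma~\ref{list}(ii),
\[x^*(s):=\frac{|G:R\C_H(s)|x(s)}{\chi'(1)}=\frac{t\,x(s)}{|\C_H(s)|\delta_R(s)}\in\CO\qquad(s\in H^0).\]
Since $[Q,s]\le Q\cap R$, coprime action yields $\delta_Q(s)=\delta_{Q\cap R}(s)$, and this number divides $\delta_R(s)$. In particular, $\C_H(R)^0\subseteq\C_H(Q)^0$. We claim that
\[\psi\delta_R/\delta_Q\equiv\iota_R\pmod\fp.\]
If $s$ centralizes $R$, this follows from \eqref{psi}. If $s$ centralizes $Q$ but not $R$, then $p$ divides $\delta_R(s)/\delta_Q(s)$. If $s$ does not centralize $Q$, then $\psi(s)\in\fp$. This proves the claim.

Now let $\beta\in(\QQ\cap\CO)\IBr(\ob)$. By (F2) and (F3),
\begin{equation}\label{pair}
\frac t{|Q|}yC^{-1}\beta^\tp=t\,[\psi x/\delta_Q,\beta]_H^0=\sum_{s\in\CS}x^*(s)\frac{\psi(s)\delta_R(s)}{\delta_Q(s)}\overline{\beta(s)}\equiv t\,[\iota_Rx,\beta]_H^0\pmod\fp,
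\end{equation}
and these numbers lie in $\CO$. As $\ob$ has defect group $D/Q$, we have $\nu(t/|Q|)=\od-h$. Thus, all entries of $p^{-h}y\widetilde C_{\ob}$ lie in $\CO\cap\ZZ[\eps,1/p]=\ZZ[\eps]$.

We apply \eqref{pair} to $\beta:=(\iota_Q\phi_0)_{\ob}$. Its coefficients lie in $\CO$ by (F1). They are rational, because $\iota_Q\phi_0$ is a rational multiple of an induced Brauer character. By Lemma~\ref{cover}, $\beta$ agrees with $c\phi_0$ on $\C_H(R)^0$, where $c\in\QQ$ and $\nu(c)=0$. So the right hand side of \eqref{pair} is $cf(\tau)\notin\fp$. Hence, some entry of $p^{-h}y\widetilde C_{\ob}$ is a unit of $\CO$. This completes Step~2 and shows that $h\ge0$.

Finally, let $\CW$ be as in Lemma~\ref{pull}. By the two steps, $\chi'$ contributes at least $2w_h(W)$ to the left hand side of Lemma~\ref{list}(iii) for the Bessel family $(\chi')_{\chi\in\Irr(B)}$. Therefore,
\[\sum_{\chi\in\Irr(B)}w_{h_R(\chi)}(W)\le\frac1qk_0(U\rtimes\CN)\tr(\CW C_b)\le\Bigl(n+\frac{q-1}n\Bigr)|Q:U|\tr(WC).\qedhere\]
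\end{proof}

\begin{proof}[Proof of Theorem~A]
Suppose that $xWx^\tp\ge1$ for all non-zero integral $x$. Passing to $(W+W^\tp)/2$ changes neither this condition nor $\tr(WC)$. Then $W$ is positive semidefinite by continuity, and $w_h(W)\ge1$ for all $h$. If $[Q,\C_G(u)]\le\pc_p(G)$, we apply Proposition~\ref{propA} with $R=\pc_p(G)$. If $D$ is abelian, then $k(B)=k_0(B)$ by \cite{KM} and we apply Theorem~B. The last assertion is Proposition~\ref{propA} for abelian $R$, since $h_R(\chi)$ is then the height of $\chi$.
\end{proof}

\section{Consequences}

We begin with bounds in which no Cartan matrix appears. The first one refines Robinson's inequality $k_0(B)\le p^d\sqrt{l(b)}$, where $d$ is the defect of $b$ (see \cite[Chapter~4]{habil}). The two weight matrices in the proof correspond to the classical argument.

\begin{Cor}\label{root}
In the situation of Theorem~B let $\od$ be the defect of $\ob$. Then
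\[k_0(B)\le k_0\bigl(\langle u\rangle\rtimes\CN\bigr)|Q:\langle u\rangle|\,p^{\od}\sqrt{l(\ob)}.\]
\end{Cor}
\begin{proof}
Let $\widetilde C:=p^{\od}C^{-1}$, and choose an integral row $x$ of height $0$ such that $m:=x\widetilde Cx^\tp$ is minimal. Both $W_1:=\widetilde C/m$ and $W_2:=\widetilde Cx^\tp x\widetilde C$ fulfill the hypothesis of Theorem~B, the latter by Lemma~\ref{hzero}. The claim follows from $\tr(W_1C)\tr(W_2C)=p^{2\od}l(\ob)$.
\end{proof}

If $l(b)=1$ and $P$ is a defect group of $b$, then \eqref{SB} reads $k_0(B)\le k_0(\langle u\rangle\rtimes\CN)|P:\langle u\rangle|$. For $p$-solvable centralizers the condition $l(b)=1$ can be removed, and $P$ can even be replaced by a vertex of any simple $b$-module. The group $G$ itself is arbitrary.

\begin{Cor}
Let $(u,b)$ be a $B$-subsection such that $\C_G(u)$ is $p$-solvable. Then for every $\phi\in\IBr(b)$ we have
\[k_0(B)\le k_0\bigl(\langle u\rangle\rtimes\CN\bigr)\Bigl(\frac{|\C_G(u):\langle u\rangle|}{\phi(1)}\Bigr)_p.\]
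\end{Cor}
\begin{proof}
By Proposition~\ref{propB}, it suffices to show that $\kappa(b)\le(|H|/\phi(1))_p$ for every block $b$ of a $p$-solvable group $H$ and every $\phi\in\IBr(b)$. We use induction on $|H|_p$. The Fong reductions (see \cite[Section~X.1]{Feit}) preserve the defect, the Cartan matrix and $(|H|/\phi(1))_p$, and they do not increase $|H|_p$. So we may assume that $\pc_{p'}(H)$ is central. If $H$ is a $p'$-group, then $\kappa(b)=1$. Otherwise $Q:=\pc_p(H)\ne1$, and we apply Proposition~\ref{kappa} and induction to the block of $H/Q$ containing $\phi$.
\end{proof}

\begin{Cor}\label{ab}
Let $B$ be a block with defect group $D$, inertial quotient $E$ and Brauer correspondent $B_D$ in $\N_G(D)$. Suppose that $k(B)\le k(B_D)$. For $u\in\Z(D)$ and $n:=|\N_E(\langle u\rangle):\C_E(u)|$ we have
\[k(B)\le\Bigl(n+\frac{|\langle u\rangle|-1}n\Bigr)|D:\langle u\rangle|.\]
\end{Cor}
\begin{proof}
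The block $B_D$ has inertial quotient $E$ too, and it has a major subsection $(u,b)$ with $|\CN|=n$. Apply Theorem~A to $B_D$ with $Q=D$ and $C=W=(1)$.
\end{proof}

For abelian $D$, the equality $k(B)=k(B_D)$ is a consequence of Alperin's blockwise Weight Conjecture (see \cite{Alperin}), a proof of which has been announced in \cite{OpenAI}. Granting that conjecture, Corollary~\ref{ab} applies to every block with abelian defect group $D$ and every $u\in D$.

The case $u=1$ of Theorem~A may be seen as a blockwise analog of Nagao's inequality $k(G)\le|Q|k(G/Q)$ (see \cite{Nagao}). It takes exactly this form whenever the bound $k(\overline B)\le\tr(WC)$ for the dominated block $\overline B$ is attained. Here is one instance.

\begin{Cor}
Let $Q$ be a normal $p$-subgroup of $G$ such that $D/Q$ is cyclic. Then $k(B)\le|Q|k(\overline B)$ for every block $\overline B$ of $G/Q$ with defect group $D/Q$ which is dominated by $B$.
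\end{Cor}
\begin{proof}
Let $l:=l(\overline B)$ and $m:=(|D/Q|-1)/l$. By Dade's theory, $k(\overline B)=l+m$, and with respect to a suitable basic set the Cartan matrix $C$ of $\overline B$ has entries $m+1$ on the diagonal and $m$ elsewhere (see \cite[Theorem~8.6]{habil}). As in \cite[Section~3]{SambaleBound}, the Gram matrix $W$ of the form $\sum x_i^2-\sum x_ix_{i+1}$ satisfies $\tr(WC)=l+m$. Now use Theorem~A with $u=1$.
\end{proof}

The following examples compare our bounds with \eqref{SA} and \eqref{SB}, and they indicate what cannot be improved.

\begin{enumerate}[(i)]
\item The group $G=\AGL(r,p)$ has only one $p$-block $B$. Let $u=1$ and $Q=\FF_p^r$, and let $\ob$ be the block of the Steinberg character of $\GL(r,p)$. Theorem~B gives $k_0(B)\le p^r$, whereas $|D|=p^{r(r+1)/2}$. The group $\GL(r,p)$ has $p^r-p^{r-1}$ irreducible characters of $p'$-degree, and it acts transitively on $\Irr(Q)\setminus\{1\}$ with stabilizer $\AGL(r-1,p)$. By induction, $k_0(B)=p^r$. Since $k(\AGL(2,2))=5$, the condition on the defect group of $\ob$ cannot be omitted from Theorem~A.

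\item Let $p=2$ and $G=(S_4\times S_4\times S_4)\cap A_{12}$. This group is solvable with $\pc_{2'}(G)=1$, so $G$ and the centralizers of its $2$-elements have only one block each. Restriction from $S_4^3$ shows that $k_0(B)=32$. Let $u=(c,c,1)$ with a $4$-cycle $c$. Then $Q:=\pc_2(\C_G(u))$ has order $32$, and $\C_G(u)/Q\cong S_3$ has a block of defect $0$. Hence, Theorem~B gives the exact value.

Now let $(v,b)$ be any subsection. Since $v^4=1$, we have $k_0(\langle v\rangle\rtimes\CN)=|\langle v\rangle|$. So the right hand side of \eqref{SB} equals $\tr(WC_b)\ge k(b)=k(\C_G(v))$. The centralizer of a $2$-element of $S_4$ has five classes if the element is even, and four otherwise. At least one component of $v$ is even, and therefore $k(\C_G(v))\ge4\cdot4\cdot5/2=40$. For the direct power $G^r$ the same arguments give $32^r$ and $40^r$ respectively.

\item Let $B$ be the principal $2$-block of $\SL(2,3)$. For both major subsections, the Cartan matrix of $b$ is twice the Cartan matrix of $A_4$. Hence, \eqref{SA} cannot give a bound below $2k(A_4)=8$. Let $u=1$, $Q=1$ and $W=8C^{-1}$. Then
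\[xWx^\tp=4(x_1^2+x_2^2+x_3^2)-(x_1+x_2+x_3)^2,\]
and $x$ has height $0$ if and only if $x_1+x_2+x_3$ is odd. Thus, $w_0(W)=3$ and $w_h(W)\ge4$ for $h>0$. Theorem~A yields $4k(B)-k_0(B)\le24$. Theorem~B for an element of order $4$ gives $k_0(B)\le4$. Together we obtain $k(B)\le7$, which is the correct value.

\item One might try to extend \eqref{SA} to a non-cyclic subgroup $Z\le\Z(D)$ in a different way, using the block of $\C_G(Z)/Z$ and the factor $k(Z\rtimes\CN_Z)$ where $\CN_Z:=\N_G(Z,b_Z)/\C_G(Z)$. This is not possible. Let $p>2$ and $G=\AGL(1,p^3)$, and let $Z\le D$ be of order $p^2$. Then $\CN_Z=\FF_p^\times$, $k(Z\rtimes\CN_Z)=2p$ and $C=(p)$. However, $k(B)=p^3>2p^2$.
\end{enumerate}

\end{document}
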